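\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb F}
\newcommand{\bC}{\mathbb C}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\mA}{\mathcal A}
\newcommand{\mB}{\mathcal B}
\newcommand{\mE}{\mathcal E}
\newcommand{\mF}{\mathcal F}
\newcommand{\mK}{\mathcal K}
\newcommand{\mL}{\mathcal L}
\newcommand{\mM}{\mathcal M}
\newcommand{\mP}{\mathcal P}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
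\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Gsc}{G^{\mathrm{sc}}}

\begin{document}
\title{On the Weil bound for non-abelian Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weil bound for the operator-valued Fourier transform on finite reductive groups. If a curve $V$ generates $G$, then $\sum_{v\in V(\bF_q)}\pi(v)$ has operator norm $O(\sqrt q)$ for every irreducible representation $\pi$ of $G(\bF_q)$ of dimension greater than one. We deduce this from a Riemann hypothesis for operator norms: on each Lusztig series, the Fourier transform of any trace function has an integral weight. The proof rests on a convexity property of the moments of $\ell$-adic kernels; a variant of the central test sheaves from Chen's work on the Braverman--Kazhdan conjectures isolates each series. We also obtain square-root cancellation for bilinear forms in trace functions of two variables, and Tao's algebraic regularity lemma with the optimal exponent $1/2$ in place of $1/4$.
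\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Weil's estimate for character sums along a curve belongs to Fourier analysis on commutative groups. Our aim is to prove it for reductive groups, where the Fourier coefficients are matrices and one has to estimate an operator norm. We begin by formulating the problem and reviewing what was known. We then state the results and their applications, and sketch the argument.

\subsection{The non-abelian Weil bound}
Let $\psi$ be a non-trivial additive character of $\bF_q$. For $(a,b)\neq(0,0)$, Weil proved that
\begin{equation}\label{weil}
\Big|\sum_{x\in\bF_q^\times}\psi(ax+bx^{-1})\Big|\le 2\sqrt q .
\end{equation}
These sums are the Fourier coefficients of a hyperbola $V\subset\mathbb G_a^2$. So \eqref{weil} says that convolution with $V(\bF_q)$, a set of about $q$ elements, has norm $O(\sqrt q)$ on functions of mean zero. In this form the statement makes sense for other groups.

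Let $G$ be a connected reductive group over $\bF_q$. For a function $f$ on $G(\bF_q)$ and a unitary representation $\pi$, put
\[
\pi(f)=\sum_{g\in G(\bF_q)}f(g)\pi(g),
\]
and let $\|\pi(f)\|$ be its operator norm.

\begin{definition}
A geometrically irreducible locally closed subvariety $V\subset G$ is \emph{generating} if the subgroup of $G(\overline\bF_q)$ generated by $V^{-1}V$ contains the derived group.
\end{definition}

For semisimple $G$ this means that $V$ lies in no coset of a proper closed subgroup. Some such condition is needed: if $V$ is a root subgroup, then $\pi(1_V)$ is $q$ times a projector.

\begin{problem}\label{problem}
Let $V\subset G$ be a generating curve of bounded degree. Is $\|\pi(1_V)\|=O(\sqrt q)$, uniformly over all irreducible $\pi$ of dimension greater than one?
\end{problem}

\begin{example}
The matrices $\left(\begin{smallmatrix}1+x^2&x\\x&1\end{smallmatrix}\right)$ include the identity and have no common eigenvector. They therefore form a generating curve in $\mathrm{SL}_2$. Here $\pi(1_V)$ is a matrix of size about $q$, and it is not scalar in general.
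\end{example}

\subsection{Earlier work}
On a commutative group, a Fourier coefficient of a trace function is the trace of Frobenius on a cohomology group, and Deligne's theorem \cite{De} applies. The resulting theory is developed in \cite{GL,K2,FFK,BS}.

On a reductive group, $\pi(f)$ is still a scalar when $f$ is a class function. For conjugacy classes one has Gluck's bound $|\chi(g)|\le Cq^{-1/2}\chi(1)$ \cite{Gl}. For conjugation-equivariant sheaves one can pass to a maximal torus. This is the setting of the $\gamma$-sheaves of Braverman and Kazhdan \cite{BK} and of \cite{C,BY,BD}.

Without equivariance there is no cohomology group whose Frobenius eigenvalues are those of $\pi(f)$. The only general method that I know is the multiplicity argument of Sarnak--Xue and Gowers \cite{SX,Go}. It gives $\|\pi(1_V)\|=O(q^{1-\delta})$ for a small $\delta>0$ depending on $G$; see Lemma \ref{saving}.

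\subsection{The main result}
A \emph{trace function} on a variety $Y$ is a sequence $f=(f_k)_{k\ge1}$ of functions $f_k:Y(\bF_{q^k})\to\bC$ which is a finite linear combination of the Frobenius traces of mixed $\ell$-adic complexes. It has a complexity $c(f)$ in the sense of \cite{SFFK}; see Section \ref{complexity}. The complexity of $1_V$ is bounded in terms of the equations of $V$, independently of $q$.

Our first theorem, applied to the constant sheaf on a curve, solves Problem \ref{problem}.

\begin{thm}\label{A}
There is a constant $C$, depending only on the root datum of $G$, with the following property. Let $V\subset G$ be generating of dimension $d$, and let $f$ be the trace function of a mixed sheaf of weights $\le0$ on $V$, extended by zero to $G$. Then
\[
\|\pi(f_1)\|\le C\,c(f)\,q^{d-1/2}
\]
for every irreducible representation $\pi$ of $G(\bF_q)$ of dimension greater than one.
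\end{thm}

There is no restriction on the characteristic or on the ramification of the sheaf. For curves the exponent is optimal (Remark \ref{sharp}).

Theorem \ref{A} comes from a statement about arbitrary trace functions on $G$. The irreducible representations of $G(\bF_{q^k})$ fall into geometric Lusztig series $\Irr_k(\theta)$, indexed by Weyl group orbits $\theta$ of tame characters of a maximal torus; see Section \ref{test}. For a Frobenius-stable $\theta$ put
\[
N_k(f,\theta)=\max_{\pi\in\Irr_k(\theta)}\|\pi(f_k)\|.
\]

\begin{thm}\label{B}
Let $f$ be a trace function on $G$, and suppose that $N_k(f,\theta)\ne0$ for some $k$. Then there is an integer $\omega$ such that
\[
N_k(f,\theta)\le C\,c(f)\,q^{k\omega/2}\quad\text{for all }k\ge1,
\qquad
\limsup_{k\to\infty}\,q^{-k\omega/2}N_k(f,\theta)>0 .
\]
The constant $C$ depends only on the root datum.
\end{thm}

When $G$ is a torus, this is Deligne's theorem for the Mellin transform of $f$ at $\theta$. Its force in general is that a saving of any size along the extensions of $\bF_q$ becomes a saving of a full factor $\sqrt q$ over $\bF_q$ itself.

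The analytic part of the proof involves no group. We view a trace function $K$ on $Y\times Z$ as a sequence of matrices $K_k$, with rows indexed by $Y(\bF_{q^k})$ and columns by $Z(\bF_{q^k})$.

\begin{thm}\label{kernel}
Let $Y$ and $Z$ be affine varieties and let $K\ne0$ be a trace function on $Y\times Z$. Then there is an integer $\omega$ such that
\[
\|K_k\|\le C\,c(K)\,q^{k\omega/2}\quad\text{for all }k\ge1,
\qquad
\limsup_{k\to\infty}\,q^{-k\omega/2}\|K_k\|>0 .
\]
The constant $C$ depends only on the dimensions of the affine spaces containing $Y$ and $Z$.
\end{thm}

\subsection{Applications}
\begin{corollary}
Let $G$ be semisimple and simply connected, and let $V\subset G$ be a generating curve. All non-trivial eigenvalues of the Cayley multigraph of $G(\bF_q)$ defined by $V(\bF_q)$ and its inverse have absolute value at most $C\sqrt q$. Here $C$ depends only on the root datum and the degree of $V$.
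\end{corollary}

\begin{proof}
For $q\ge4$ the group $G(\bF_q)$ is perfect, so Theorem \ref{A} applies to all its non-trivial irreducible representations. The fields with $q\le3$ are covered by enlarging $C$.
\end{proof}

These graphs have degree about $2q$, so they meet the Ramanujan bound up to a constant factor.

\begin{corollary}\label{bilinear}
Let $Y,Z$ be geometrically irreducible affine varieties of dimensions $d,e$. Let $\mF$ be a geometrically irreducible lisse sheaf, pure of weight $0$, on a smooth dense open subset of $Y\times Z$. Let $K$ be its trace function, extended by zero. Assume that there is no dense open subset on which $\mF$ is geometrically isomorphic to an external tensor product. Then, for all complex coefficients $\alpha,\beta$,
\[
\Big|\sum_{y,z}\alpha(y)\beta(z)K_1(y,z)\Big|\le C\,c(K)\,q^{(d+e-1)/2}\|\alpha\|_2\|\beta\|_2 ,
\]
with $C$ as in Theorem \ref{kernel}.
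\end{corollary}

For example, let $P(y,z)$ be a polynomial of degree less than $p$ which is not of the form $P_1(y)+P_2(z)$. Then the $q\times q$ matrix $\psi(P(y,z))$ has norm at most $C\sqrt q$, where $C$ depends only on $\deg P$. No such matrix has norm less than $\sqrt q$. The usual Cauchy--Schwarz argument gives $q^{3/4}$. As far as I know, the exponent $1/2$ was available only for special kernels, such as those diagonalized by the characters of a commutative group; see for example \cite{FKM}.

\subsection{The algebraic regularity lemma}
A subset of $\bF_q^n$ is \emph{$M$-definable} if $n\le M$ and the subset is defined, with parameters, by a formula of length at most $M$ in the language of rings.

\begin{thm}\label{regularity}
For every $M$ there is a constant $C$ with the following property. Let $X$, $X'$ be non-empty $M$-definable sets over a finite field $\bF_q$, and let $E\subset X\times X'$ be $M$-definable. Then there are partitions $X=\bigsqcup X_i$ and $X'=\bigsqcup X'_j$ into $C$-definable sets, with $|X_i|\ge|X|/C$ and $|X_j'|\ge|X'|/C$, such that
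\[
\Big||E\cap(A\times A')|-d_{ij}|A||A'|\Big|\le Cq^{-1/2}\big(|A||A'||X_i||X_j'|\big)^{1/2}
\]
for all $A\subset X_i$ and $A'\subset X_j'$. Here $d_{ij}$ is the density of $E$ in $X_i\times X_j'$.
\end{thm}

Tao \cite{T} proved this with $Cq^{-1/4}|X_i||X_j'|$ on the right, in large characteristic. Pillay and Starchenko \cite{PS}, and independently Hrushovski, removed the restriction on the characteristic. Paley graphs show that the exponent $1/2$ cannot be improved.

\subsection{Outline of the proof}
Theorem \ref{A} is proved in three steps.

Step 1. To isolate a series in Theorem \ref{B}, we adapt a sheaf from Chen's proof of the Braverman--Kazhdan conjectures \cite{C}. To each orbit $\theta$ he attaches a conjugation-equivariant sheaf $\mM_\theta$, built from a coinvariant algebra. Convolution with $\mM_\theta$ extracts the fibre of the Mellin transform at $\theta$, so a statement about a wildly ramified sheaf can be tested one orbit at a time. Chen applies this to central sheaves. A variant of $\mM_\theta$ has bounded complexity and projects onto $\Irr_k(\theta)$ for all $k$ at once (Proposition \ref{projector}). This turns $N_k(f,\theta)$ into the norm of an $\ell$-adic kernel. The vanishing theorem of \cite{C} itself is not needed.

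Step 2. For a kernel $K$, the moment $\tr(K_kK_k^*)^m$ grows like $q^{ka_m}$. The exponent $a_m$ is an integer, because the moment is the mean square of a trace function. It is convex in $m$, by the Cauchy--Schwarz inequality. A convex sequence of integers with bounded increments is eventually linear, and its slope is the integer $\omega$. This observation is the main new point. The bounds of \cite{SFFK} show that the Betti numbers involved grow at most exponentially in $m$, so we can let $m\to\infty$ over a fixed field. That last device is the power trick of Rankin and Deligne. Traces of powers of $\ell$-adic kernels, as functions of both $k$ and $m$, were considered by Kontsevich \cite{Ko}.

Step 3. The multiplicity argument gives a small saving as $k\to\infty$. Since $\omega$ is an integer, the saving is at least $\sqrt q$.

\begin{remark}
We do not obtain the best constant in Theorem \ref{A}. For $d\ge2$ we do not determine the integer $\omega$, which can be smaller than $2d-1$.
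\end{remark}

\subsection{Organization}
Section 2 fixes notation. Section 3 treats complexity and mean squares of trace functions. Section 4 constructs the sheaves $\mM_\theta$. Theorem \ref{kernel} is proved in Section 5, and Theorems \ref{A} and \ref{B} in Section 6. Section 7 contains the proofs of Corollary \ref{bilinear} and Theorem \ref{regularity}, which depend only on Sections 3 and 5.

\section{Notations}

\subsection{}
Fix a prime $\ell\neq p=\operatorname{char}\bF_q$ and an isomorphism $\Ql\simeq\bC$. We write $Q=q^k$. Varieties are quasi-projective over $\bF_q$ and need not be irreducible. The base change of $Y$ to $\overline\bF_q$ is $\overline Y$, and $F$ denotes Frobenius. Mixed complexes are understood as in \cite{De}, so their weights are integers. The Frobenius trace of $\mK$ over $\bF_Q$ is $t_{\mK,k}$.

An affine variety $Y$ comes with a closed embedding of $\overline Y$ in an affine space, whose dimension we call the \emph{ambient dimension}. Products carry the product embedding. A variety or a morphism has \emph{bounded degree} if it is given, in a projective space of bounded dimension, by a bounded number of equations and inequations of bounded degree.

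We use counting measures. The operator norm of a matrix is $\|\cdot\|$. The $\ell^2$-norm of a function or of a matrix is $\|\cdot\|_2$. Except in Section \ref{regproof}, the symbols $O$ and $o$ refer to $k\to\infty$ with all other data fixed. The letter $C$ is reserved for constants whose dependence is specified.

\subsection{}
We fix an $F$-stable Borel subgroup $B\subset G$ and an $F$-stable maximal torus $T\subset B$, with Weyl group $W$. The simply connected cover of the derived group is $\Gsc$. For each root datum we choose once and for all an affine embedding of the Chevalley group scheme over $\bZ$, and we use it for $\overline G$. All morphisms attached to $G$ below then have degree bounded in terms of the root datum. If $G$ has rank $r$, the order formula gives
\begin{equation}\label{order}
2^{-r}Q^{\dim G}\le|G(\bF_Q)|\le2^rQ^{\dim G}.
\end{equation}

\section{Trace functions and complexity}\label{complexity}

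\subsection{Complexity}
Sawin, Forey, Fres\'an and Kowalski attach a non-negative integer $c(\mK)$ to a complex on a variety embedded in projective space. It depends only on the pull-back of $\mK$ to $\overline\bF_q$. We use the following properties; see \cite[Theorems 6.8 and 6.15, Propositions 6.14, 6.21 and 7.5]{SFFK}. All the constants are independent of $p$ and $\ell$.

\begin{enumerate}
\item[(a)] We have $\sum_i\dim H^i_c(\overline Y,\mK)\le c(\mK)$. Complexity is invariant under shifts, is subadditive in distinguished triangles, and does not increase on passing to a direct summand.
\item[(b)] On an affine variety, $c(\mK\otimes\mK')\le Cc(\mK)c(\mK')$ and $c(\mathbb D\mK)\le Cc(\mK)$. The complexities of the simple constituents of the perverse cohomology sheaves of $\mK$ have sum at most $Cc(\mK)$. Here $C$ depends only on the ambient dimension.
\item[(c)] If $\phi$ has bounded degree, then $\phi^*$ and $\phi_!$ multiply complexity by at most a bounded factor.
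\item[(d)] The constant sheaf on a variety of bounded degree has bounded complexity. So do the Kummer and Artin--Schreier sheaves attached to functions of bounded degree, uniformly in the character.
\end{enumerate}

In (b) we have applied the results of \cite{SFFK} to the ambient affine space. This is legitimate because direct image under a closed embedding commutes with all the operations involved. It is essential for us that these bounds are linear in each argument.

\begin{definition}
A \emph{trace function} on $Y$ is a sequence of the form $f_k=\sum_i\lambda_it_{\mK_i,k}$, where the sum is finite, $\lambda_i\in\bC$, and the $\mK_i$ are mixed complexes. Its complexity $c(f)$ is the infimum of $\sum_i|\lambda_i|c(\mK_i)$ over all such expressions.
\end{definition}

By the Grothendieck trace formula, trace functions are stable under products, pull-backs and summation along fibres, with the bounds given by (b) and (c).

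\begin{lemma}\label{operations}
Let $Y,Z,Y'$ be affine varieties. In the following, $C$ depends only on their ambient dimensions.
\begin{enumerate}
\item If $f$ is a trace function on $Y$, then so is its complex conjugate, and $c(\bar f)\le Cc(f)$.
\item If $K$ and $K'$ are trace functions on $Y\times Z$ and $Z\times Y'$, then the matrix product $KK'$ is a trace function, and $c(KK')\le Cc(K)c(K')$.
\item Let $f$ be a trace function on $Y$ and put $s(k)=\sum_yf_k(y)$. If $s(k)=O(\rho^k)$ for some $\rho>0$, then $|s(k)|\le c(f)\rho^k$ for all $k\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The function $t_\mK$ is a signed sum of the functions $t_\mP$, where $\mP$ runs through the simple constituents of the perverse cohomology of $\mK$. Each $\mP$ is pure of some weight $v$ \cite[5.3.4]{BBD}. By a theorem of Gabber, $\overline{t_\mP}$ is the trace function of $(\mathbb D\mP)(-v)$; see \cite[Lemma 1.8.1]{K1}. Now apply (a) and (b).

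(2) The product is obtained by two pull-backs, a tensor product and a direct image with compact support. On the ambient affine spaces, all the maps used are coordinate projections. Apply (b) and (c).

(3) By the trace formula and (a), we have $s(k)=\sum_\alpha n_\alpha\alpha^k$, where the $\alpha$ are distinct non-zero complex numbers and $\sum|n_\alpha|\le c(f)$. The series $\sum_ks(k)x^k$ has a pole at $\alpha^{-1}$ whenever $n_\alpha\ne0$, and it converges for $|x|<\rho^{-1}$. Hence $|\alpha|\le\rho$ whenever $n_\alpha\neq0$.
\end{proof}

\subsection{Mean squares}
In general a sum of values of a trace function grows like a half-integral power of $Q$. For a mean square the power is integral.

\begin{prop}\label{meansquare}
Let $f\ne0$ be a trace function on $Y$. Then there is an integer $a$ such that $\|f_k\|_2^2$ is $O(Q^a)$ but not $o(Q^a)$.
\end{prop}

\begin{proof}
Stratify $Y$ by smooth connected subvarieties on which the cohomology sheaves of the complexes defining $f$ are lisse. Then $\|f_k\|^2_2$ is a sum of non-negative contributions of the strata. It is enough to treat each stratum on which $f\ne0$ and take the largest exponent. So assume that $Y$ is smooth and connected of dimension $d$, and that
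\[
f=\sum_i\lambda_it_{\mF_i},\qquad\lambda_i\ne0,
\]
where the $\mF_i$ are pairwise non-isomorphic irreducible mixed lisse sheaves on $Y$. Each $\mF_i$ is pure \cite[3.4.1]{De}. Let $v$ be the largest weight that occurs, let $I$ be the set of indices of weight $v$, and put $g=\sum_{i\in I}\lambda_it_{\mF_i}$. Then
\begin{equation}\label{lower}
\|f_k-g_k\|_2^2=O(Q^{v+d-1}).
\end{equation}

For $j\in I$ we have $\overline{t_{\mF_j,k}}=Q^vt_{\mF_j^\vee,k}$. By \cite[3.3.1]{De},
\begin{equation}\label{top}
\|g_k\|_2^2=Q^{v+d}\big(u(k)+O(Q^{-1/2})\big),
\qquad
u(k)=\sum_{i,j\in I}\lambda_i\bar\lambda_j\tr(F^k,H_{ij}),
\end{equation}
where $H_{ij}=H^{2d}_c(\overline Y,\mF_i\otimes\mF_j^\vee)(d)$. The eigenvalues of $F$ on $H_{ij}$ have absolute value $1$, so $u$ is bounded.

The space $H_{ij}$ is the sum, over the connected components of $\overline Y$, of the geometric coinvariants of $\mF_i\otimes\mF_j^\vee$. This tensor product is a semisimple representation of $\pi_1(Y)$, by Chevalley's theorem. Hence $F$ acts semisimply on $H_{ij}$. The multiplicity of the eigenvalue $1$ is therefore the dimension of the $\pi_1(Y)$-coinvariants, which is $\delta_{ij}$ by Schur's lemma. It follows that
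\[
\lim_{n\to\infty}\frac1n\sum_{k=1}^nu(k)=\sum_{i\in I}|\lambda_i|^2>0 .
\]
Thus $u(k)$ does not tend to zero. By \eqref{lower} and \eqref{top}, we can take $a=v+d$.
\end{proof}

\section{The sheaves $\mM_\theta$}\label{test}

\subsection{Lusztig series}
By a \emph{tame character} $\chi$ we mean a Kummer local system $\mL_\chi$ on $\overline T$ of finite order prime to $p$, trivialized at the identity. The group $W$ and the Frobenius act on these. For $w\in W$, the tame characters fixed by $wF^k$ correspond bijectively, by taking traces, to the characters of the finite torus $T^{wF^k}$. Let $R_{w,k}(\chi)$ be the associated Deligne--Lusztig virtual character of $G(\bF_Q)$.

For an $F^k$-stable $W$-orbit $\theta$, let $\Irr_k(\theta)$ be the set of irreducible constituents of the $R_{w,k}(\chi)$ with $\chi\in\theta$. These sets partition the irreducible representations of $G(\bF_Q)$ \cite[6.3, 7.7]{DL}. The degree $r_{w,k}$ of $R_{w,k}(\chi)$ does not depend on $\chi$, and the regular character is $|W|^{-1}\sum_{w,\chi}r_{w,k}R_{w,k}(\chi)$ \cite[7.1, 7.5]{DL}. Projecting this identity to one series gives
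\begin{equation}\label{regular}
\sum_{\pi\in\Irr_k(\theta)}\dim\pi\cdot\tr\pi
=\frac1{|W|}\sum_{w\in W}\ \sum_{\substack{\chi\in\theta\\ wF^k\chi=\chi}}r_{w,k}R_{w,k}(\chi).
\end{equation}

\subsection{Induction}
Let $\widetilde G=\{(g,xB):x^{-1}gx\in B\}$, with its natural maps $\mathrm p:\widetilde G\to G$ and $\mathrm q:\widetilde G\to T$. Put $\Ind=\mathrm p_!\mathrm q^*$, with no shift. For a local system $\mL$ on $T$, the complex $\Ind(\mL)[\dim G]$ is the intermediate extension of its restriction to the regular semisimple locus. Over that locus $\mathrm p$ is a $W$-torsor. Consequently a $W$-equivariant structure on $\mL$ gives an action of $W$ on $\Ind(\mL)$.

We need the following comparison. If $wF^k\chi=\chi$, then $wF^k$ defines a Weil structure on $\Ind(\mL_\chi)$, and
\begin{equation}\label{LS}
\tr\big(wF^k,\Ind(\mL_\chi)_g\big)=R_{w,k}(\chi)(g),\qquad g\in G(\bF_Q).
\end{equation}
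This was proved by Lusztig \cite{Lu} under restrictions on $p$ and $q$, and by Shoji \cite[Theorem 5.5]{Sh} in general. See \cite{GRV} for a recent proof.

Let $\mathsf H=H^*(\overline{G/B},\Ql)$ be the stalk of $\Ind(\Ql)$ at the identity. It lives in even degrees and is the coinvariant algebra of $W$. We regard it as a mixed sheaf on a point, placed in degree zero, with an action of $W$. By \eqref{LS},
\begin{equation}\label{degree}
\tr(wF^k,\mathsf H)=r_{w,k}.
\end{equation}

\subsection{The projectors}
Let $\theta$ be an $F$-stable orbit. The trivializations at the identity make $\bigoplus_{\chi\in\theta}\mL_\chi$ into a $W$-equivariant sheaf on $T$, defined over $\bF_q$ and pure of weight $0$. Define
\[
\mE_\theta=\mathsf H\otimes\bigoplus_{\chi\in\theta}\mL_\chi,
\qquad
\mM_\theta=\Ind(\mE_\theta)^W .
\]
These are variants of the objects with the same names in \cite[Sections 5 and 6]{C}. Chen uses the coinvariant algebra of the reflection group attached to $\chi$, with its natural unipotent monodromy. Traces do not see that monodromy. Using the coinvariant algebra of all of $W$ gives the following normalization.

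\begin{prop}\label{projector}
The complex $\mM_\theta$ is mixed, and its complexity is bounded in terms of the root datum. Put $\mu_k(g)=t_{\mM_\theta,k}(g^{-1})$. For every $k\geq1$ and every irreducible representation $\pi$ of $G(\bF_Q)$,
\[
\pi(\mu_k)=\begin{cases}|G(\bF_Q)|\cdot\mathrm{id}&\text{if }\pi\in\Irr_k(\theta),\\0&\text{otherwise.}\end{cases}
\]
\end{prop}

\begin{proof}
Geometrically, $\mE_\theta$ is a sum of at most $|W|^2$ Kummer sheaves. The first assertion therefore follows from \cite[3.3.1]{De} and from (a), (c) and (d).

The trace of $F^k$ on a stalk of $\mM_\theta$ is the average over $w$ of the traces of $wF^k$ on the stalk of $\mathsf H\otimes\bigoplus_\chi\Ind(\mL_\chi)$. Only the summands with $wF^k\chi=\chi$ contribute. By \eqref{LS} and \eqref{degree}, the function $t_{\mM_\theta,k}$ is the right side of \eqref{regular}. The left side of \eqref{regular} and Schur orthogonality give the formula for $\pi(\mu_k)$.
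\end{proof}

\section{Weights of kernels}

\subsection{Proof of Theorem \ref{kernel}}
For $m\ge1$ let $K^{(m)}=KK^*KK^*\cdots$ be the alternating product with $m$ factors, and put
\[
S_m(k)=\|K^{(m)}_k\|_2^2=\tr(K_kK_k^*)^m=\sum_is_i(k)^{2m},
\]
where the $s_i(k)$ are the singular values of $K_k$. Since $K\ne0$, the last expression shows that $K^{(m)}\ne0$.

By Lemma \ref{operations}(1) and (2), $K^{(m)}$ is a trace function on $Y\times Y$ or on $Y\times Z$. Moreover, there is a constant $C$, depending only on the ambient dimensions and not on $m$, such that
\begin{equation}\label{growth}
c\big(|K^{(m)}|^2\big)\le\big(Cc(K)\big)^{2m}.
\end{equation}
Here $|K^{(m)}|^2$ denotes the pointwise square of the absolute value.

By Proposition \ref{meansquare}, there is an integer $a_m$ such that $S_m(k)$ is $O(Q^{a_m})$ but not $o(Q^{a_m})$. The formula in terms of singular values gives
\[
S_m(k)^2\le S_{m-1}(k)S_{m+1}(k)\quad(m\ge2),
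\qquad
S_{m+1}(k)\le S_1(k)S_m(k).
\]
Hence
\[
a_m-a_{m-1}\le a_{m+1}-a_m\le a_1 .
\]
So the increments $a_{m+1}-a_m$ form a non-decreasing sequence of integers which is bounded above. They are eventually equal to an integer $\omega$, and they never exceed it. In particular,
\begin{equation}\label{linear}
a_m\le a_1+(m-1)\omega\qquad(m\ge1).
\end{equation}

Now fix $k$. Lemma \ref{operations}(3), together with \eqref{growth} and \eqref{linear}, gives
\[
\|K_k\|^{2m}\le S_m(k)\le\big(Cc(K)\big)^{2m}Q^{a_1+(m-1)\omega}
\]
for every $m$. Taking $2m$-th roots and letting $m\to\infty$, we obtain $\|K_k\|\le Cc(K)Q^{\omega/2}$.

For the second assertion, choose $m$ with $a_{m+1}=a_m+\omega$. If $\|K_k\|$ were $o(Q^{\omega/2})$, then
\[
S_{m+1}(k)\le\|K_k\|^2S_m(k)=o(Q^{a_{m+1}}).
\]
This contradicts the definition of $a_{m+1}$. \qed

\subsection{Improving a qualitative bound}
\begin{corollary}\label{improve}
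Let $K$ be a trace function on $Y\times Z$, and let $v$ and $n\ge1$ be integers. Suppose that $\|K_k\|=o(Q^{v/2})$ as $k\to\infty$ through the integers $k\equiv1\pmod n$. Then
\[
\|K_1\|\le Cc(K)q^{(v-1)/2},
\]
with $C$ as in Theorem \ref{kernel}.
\end{corollary}

\begin{proof}
Put $K'_k=\big(n^{-1}\sum_{\zeta^n=1}\zeta^{k-1}\big)K_k$. Multiplication by $\zeta^k$ is a twist by a geometrically constant sheaf. So $K'$ is a trace function with $c(K')\le c(K)$. It equals $K_k$ for $k\equiv1\pmod n$ and vanishes for all other $k$. If $K'=0$ there is nothing to prove. Otherwise the integer $\omega$ attached to $K'$ by Theorem \ref{kernel} is less than $v$.
\end{proof}

The hypothesis of Corollary \ref{improve} requires no uniformity, while its conclusion is uniform.

\section{Proof of Theorems \ref{A} and \ref{B}}

In this section $C$ depends only on the root datum.

\subsection{Proof of Theorem \ref{B}}
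With $\mu$ as in Proposition \ref{projector}, define a trace function on $G\times G$ by
\[
K_k(g,h)=(f_k*\mu_k)(gh^{-1}).
\]
By that proposition and by (b) and (c), we have $c(K)\le Cc(f)$. The matrix $K_k$ is the action of $f_k*\mu_k$ on the regular representation. Therefore
\[
\|K_k\|=\max_\pi\|\pi(f_k)\pi(\mu_k)\|=|G(\bF_Q)|\,N_k(f,\theta).
\]
Apply Theorem \ref{kernel} to $K$, subtract $2\dim G$ from the resulting integer, and use \eqref{order}. \qed

\subsection{A first saving}
Let $V$, $d$ and $f$ be as in Theorem \ref{A}. The image of $\Gsc(\bF_Q)$ in $G(\bF_Q)$ is a normal subgroup with abelian quotient, because the commutator map of $G$ lifts to $\Gsc$. Call an irreducible representation of $G(\bF_Q)$ \emph{essential} if it is non-trivial on this subgroup. An essential representation has no non-zero $\Gsc(\bF_Q)$-fixed vector. Every irreducible representation of dimension greater than one is essential.

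The next lemma is the argument of \cite{SX,Go}.

\begin{lemma}\label{saving}
The maximum of $\|\pi(f_k)\|$ over the essential representations $\pi$ of $G(\bF_Q)$ is $o(Q^d)$.
\end{lemma}

\begin{proof}
The subgroup $L$ generated by $V^{-1}V$ is closed, connected and defined over $\bF_q$. For some $m$, the map
\[
\phi:V^{2m}\to L,\qquad(v_1,\dots,v_{2m})\mapsto v_1^{-1}v_2\cdots v_{2m-1}^{-1}v_{2m}
\]
is surjective \cite[Proposition 2.2]{Bo}. Since $V^{2m}$ is geometrically irreducible, there is a dense open subset $L'\subset L$ over which the fibres of $\phi$ have dimension $2md-\dim L$. The complement of $\phi^{-1}(L')$ has dimension less than $2md$.

The functions $f_k$ are bounded independently of $k$, since the weights are $\le0$. Let $h$ be the function on $L(\bF_Q)$ obtained by summing
$\overline{f_k(v_1)}f_k(v_2)\cdots\overline{f_k(v_{2m-1})}f_k(v_{2m})$
along the fibres of $\phi$. Then $\pi(h)=(\pi(f_k)^*\pi(f_k))^m$. Write $h=h'+h''$, where $h'$ is supported on $L'$ and $h''$ on its complement. Counting points gives
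\[
\max|h'|=O(Q^{2md-\dim L}),\qquad\sum_g|h''(g)|=O(Q^{2md-1}).
\]

Let $\tau$ be an irreducible constituent of the restriction of $\pi$ to $L(\bF_Q)$. The Plancherel formula for $L(\bF_Q)$ gives
\[
\dim\tau\cdot\|\tau(h')\|^2\le|L(\bF_Q)|\,\|h'\|_2^2=O(Q^{4md}).
\]
As $V$ is generating, $L(\bF_Q)$ contains the image of $\Gsc(\bF_Q)$. As $\pi$ is essential, $\tau$ is non-trivial on this image. For large $Q$, every non-trivial representation of $\Gsc(\bF_Q)$ has dimension at least $(Q-1)/2$ \cite{LS}. Hence $\|\pi(h')\|=O(Q^{2md-1/2})$, and
\[
\|\pi(f_k)\|^{2m}=\|\pi(h)\|=O(Q^{2md-1/2})
\]
uniformly in $\pi$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Let $\nu_k$ be the function on $G(\bF_Q)$ that counts preimages in $\Gsc(\bF_Q)$, and put
\[
f'_k=|\Gsc(\bF_Q)|\,f_k-f_k*\nu_k .
\]
This is a trace function, and $c(f')\le Cc(f)$ by (b), (c) and (d). If $\pi$ is essential, then $\pi(f'_k)=|\Gsc(\bF_Q)|\,\pi(f_k)$. Otherwise $\pi(f_k')=0$.

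Let $\pi$ be an irreducible representation of $G(\bF_q)$ of dimension greater than one, and let $\Irr_1(\theta)$ be its series. Put $e=\dim\Gsc$. By Lemma \ref{saving},
\[
N_k(f',\theta)=o(Q^{e+d}).
\]
Either all these numbers vanish, or the integer $\omega$ of Theorem \ref{B} satisfies $\omega\le2(e+d)-1$. In both cases
\[
|\Gsc(\bF_q)|\,\|\pi(f_1)\|\le N_1(f',\theta)\le Cc(f)q^{e+d-1/2}.
\]
The theorem follows from \eqref{order} applied to $\Gsc$. \qed

\begin{remark}\label{sharp}
Let $G\neq1$ be semisimple and let $V$ be a curve. The group $G(\bF_q)$ has a bounded number $n$ of one-dimensional representations. The Plancherel formula gives
\[
\max_{\dim\pi>1}\|\pi(1_V)\|^2\ge|V(\bF_q)|-\frac{n|V(\bF_q)|^2}{|G(\bF_q)|}.
\]
Since $\dim G\ge3$, the right side is asymptotic to $q$. So the exponent in Theorem \ref{A} is attained for every generating curve.
\end{remark}

\section{Bilinear forms and regularity}

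\subsection{Proof of Corollary \ref{bilinear}}
By Corollary \ref{improve}, it is enough to show that $\|K_k\|=o(Q^{(d+e)/2})$. Let $\Omega\subset Y\times Z$ be the open set on which $\mF$ is defined. Shrinking $\Omega$ changes $K_k$ by a matrix of $\ell^2$-norm $O(Q^{(d+e-1)/2})$. So we may replace $Y$ and $Z$ by smooth dense open subsets.

For a geometric point $y$ of $Y$, let $\mF_y$ be the restriction of $\mF$ to the fibre $\Omega_y\subset\overline Z$. Consider the constructible set
\[
\Delta=\{(y,y'):H^{2e}_c(\Omega_y\cap\Omega_{y'},\mF_y\otimes\mF_{y'}^\vee)\ne0\}.
\]
The $(y,y')$ entry of $K_kK_k^*$ is always $O(Q^e)$. By \cite[3.3.1]{De}, it is $O(Q^{e-1/2})$ outside $\Delta$. Both estimates are uniform in $(y,y')$, by constructibility. If $\Delta$ is not dense in $Y\times Y$, it follows that
\[
\|K_k\|^4\le\|K_kK_k^*\|_2^2=O(Q^{2d+2e-1}),
\]
and we are done.

Suppose that $\Delta$ is dense, and work over $\overline\bF_q$. Choose $y'$ such that $(y,y')\in\Delta$ for all $y$ in a dense open subset of $Y$. Put $Z'=\Omega_{y'}$ and $\Omega'=\Omega\cap(Y\times Z')$. The functor $H^{2e}_c$ is right exact. So there is an irreducible constituent $\mB$ of $\mF_{y'}$ for which the sheaf
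\[
\mA=R^{2e}\pr_{Y!}\big(\mF|_{\Omega'}\otimes\pr_{Z'}^*\mB^\vee\big)(e)
\]
has dense support. After shrinking $Y$, it is lisse and non-zero.

The map $\pr_Y:\Omega'\to Y$ is smooth of relative dimension $e$. By adjunction, the identity of $\mA$ gives a non-zero map $\mF\to\mA\boxtimes\mB$ on $\Omega'$. The group $\pi_1(\Omega')$ surjects onto $\pi_1(Y)\times\pi_1(Z')$. Hence the irreducible constituents of $\mA\boxtimes\mB$ on $\Omega'$ are the sheaves $\mA'\boxtimes\mB$, where $\mA'$ is a constituent of $\mA$. Since $\mF$ is irreducible, it is isomorphic to one of them. This contradicts the hypothesis. \qed

\subsection{Proof of Theorem \ref{regularity}}\label{regproof}
Here ``bounded'' and all implied constants depend only on $M$. We may assume that $q$ is large, since otherwise the trivial partitions work. We use two facts about definable sets.

\begin{enumerate}
\item[(i)] A non-empty $M$-definable set has $\lambda q^d+O(q^{d-1/2})$ points, where $\lambda$ is a positive rational number of bounded height and $d$ is an integer. It is contained in a closed subvariety of dimension $d$ and bounded degree \cite{CDM}.
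\item[(ii)] An $M$-definable set is a Boolean combination of boundedly many sets of the form $\{x:\exists t\in\bF_q,\ P(x,t)=0\}$, where $P$ is a polynomial of bounded degree and $t$ is a single variable \cite{Ki}.
\end{enumerate}

Take the partitions given by Tao's lemma \cite{T,PS}. We show that they satisfy the stronger estimate. Fix a pair of cells, rename them $X$ and $X'$, and replace $E$ by its intersection with $X\times X'$.

By (i), we have $X\subset Y(\bF_q)$ and $X'\subset Z(\bF_q)$, where $Y$ and $Z$ are affine varieties of bounded degree, $|X|\asymp q^d$, $|X'|\asymp q^e$, $d=\dim Y$ and $e=\dim Z$. Also by (i), the density of $E$ is $\delta+O(q^{-1/2})$, where $\delta$ is a rational number of bounded height. Put
\[
\kappa=1_E-\delta\,1_{X\times X'}.
\]
It suffices to prove that
\begin{equation}\label{goal}
\|\kappa\|=O(q^{(d+e-1)/2}).
\end{equation}
Indeed, we then pair $\kappa$ with $1_A$ and $1_{A'}$. Replacing $\delta$ by the true density costs only $O(q^{-1/2}|A||A'|)$.

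We first extend $\kappa$ to a trace function. Consider a set as in (ii). It contains the closed locus where the polynomial $P(x,\cdot)$ is zero. Off that locus, let $n(x)\in\{0,\dots,\deg P\}$ be the number of roots of $P(x,\cdot)$ in $\bF_q$. The indicator function of the set is there equal to
\[
1-\prod_{j=1}^{\deg P}\big(1-n(x)/j\big).
\]
The function $n$ counts the rational points in the fibres of a quasi-finite morphism, and products of such functions correspond to fibre products. Therefore $\kappa=K_1$, where
\[
K=\frac1D\sum_\nu n_\nu\,t_{\phi_{\nu!}\Ql}.
\]
Here the $\phi_\nu:\Gamma_\nu\to Y\times Z$ are boundedly many quasi-finite morphisms of bounded degree, and $D\geq1$ and the $n_\nu$ are bounded integers. In particular, $c(K)$ is bounded.

Now consider
\[
S_2(k)=\sum_{y,y',z,z'}K_k(y,z)K_k(y,z')K_k(y',z)K_k(y',z').
\]
The number $D^4S_2(k)$ is a bounded integral combination of the numbers of $\bF_Q$-points of varieties of bounded degree that are quasi-finite over $Y^2\times Z^2$. By the Lang--Weil estimate,
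\begin{equation}\label{LW}
S_2(k)=Q^{2d+2e}\big(\gamma(k)+O(Q^{-1/2})\big).
\end{equation}
Here $D^4\gamma(k)$ is the corresponding combination of the numbers of geometric components of dimension $2d+2e$ that are fixed by $F^k$. Thus $\gamma$ is periodic and takes values in $D^{-4}\bZ$.

Take $k=1$ and fix $(y',z')$. The sum over $(y,z)$ in $S_2(1)$ pairs $\kappa$ with a product of a bounded real function of $y$ and a bounded real function of $z$. Such a pairing is at most a constant times $\max_{A,A'}|\sum_{A\times A'}\kappa|$, which is $O(q^{d+e-1/4})$ by Tao's lemma. Summing over $(y',z')$ gives
\[
S_2(1)=O(q^{2d+2e-1/4}).
\]
Comparing with \eqref{LW}, we get $\gamma(1)=O(q^{-1/4})$. Since $D$ is bounded and $q$ is large, $\gamma(1)=0$.

Hence $\gamma(k)=0$ for all $k$ congruent to $1$ modulo the period of $\gamma$. Along these $k$, we have $\|K_k\|^4\le S_2(k)=o(Q^{2d+2e})$. Corollary \ref{improve} with $v=d+e$ now gives \eqref{goal}. \qed

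\end{document}
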